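\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P^J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{The Huse--Fisher power law for the dilute Ising model}
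\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics in the plus phase of the Ising model with independent ferromagnetic couplings. We prove that the averaged spin autocorrelation equals $t^{-\alpha+o(1)}$ for some $\alpha\in(0,\infty)$, as Huse and Fisher predicted in 1987, and we give a variational formula for $\alpha$. The result holds in every dimension $d\geq2$, for every non-degenerate bounded law of the couplings, throughout the regime of slab percolation. A power-law upper bound was previously known only for $d=2$, and the existence of the exponent was open in every dimension.

\medskip\noindent
\emph{Keywords:} Dilute Ising model, Glauber dynamics, Coarse graining, Surface tension, Weak Poincar\'e inequality.

\noindent\emph{MSC:} 60K35, 82C44, 82B44.
\end{abstract}

\section{Introduction}

Random couplings change the relaxation of a ferromagnet much more than its equilibrium. Huse and Fisher~\cite{HF} gave the following reason. In the plus phase, consider a minus droplet of diameter $N$ whose boundary lies on a surface of weak couplings. Such a droplet occurs with probability $\exp(-cN^{d-1})$. To disappear it has to drag its boundary through stronger couplings, and this takes a time $\exp(c'N^{d-1})$. The spatial average of the spin autocorrelation should therefore decay like $t^{-\alpha}$, where $\alpha$ is the smallest possible ratio $c/c'$.

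The rigorous study of this prediction is due to Wouts. He extended the coarse graining of Pisztora~\cite{Pi} to random media under an assumption of slab percolation~\cite{W08}, and then analysed the surface tension and its large deviations~\cite{W09}. In~\cite{W12} he proved a power-law lower bound on the autocorrelation for all $d\geq2$, and a power-law upper bound for $d=2$. The slow relaxation above the critical temperature has a different origin; see~\cite{ACCMM}.

Two questions remained. The first is whether the decay is polynomial at all when $d\geq3$. The usual method compares the dynamics with that in a box of side $N$. The relaxation time of the box is at most $\exp(CN^{d-1})$, while the influence of its boundary is of order $\exp(-cN)$, so the method cannot give more than $\exp(-c(\log t)^{1/(d-1)})$. The same obstacle appears for uniform couplings~\cite{GS}. In that case it was recently overcome by Galanis and \v Stefankovi\v c~\cite{GaS}, who obtain polynomial convergence within a phase from the disagreements between equilibrium samples; see also~\cite{GG} for the uniform planar model. The second question is whether there is an exponent. For this one has to show that pinned droplets are the only cause of slow relaxation, and to compute both their probability and their lifetime to leading order.

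In this article we answer both questions, in every dimension. As in~\cite{W08} we assume slab percolation, and we make no other assumption on the temperature.

We add a few words on the method and its sources. The main tool is a coarse graining for \emph{two} independent samples in the same medium. It shows that where they are in the same phase they differ only on small clusters, which can be exchanged between them at no cost. Exchanges of this kind appear in~\cite{CMR,Sh}. We use them to build canonical paths in the manner of~\cite{JS} and obtain a weak Poincar\'e inequality~\cite{RW}, which is also the general route of~\cite{GaS}. The new point is that we apply the exchange to \emph{atypical} configurations: any two sets of configurations with nearly the same macroscopic profile communicate in time $\exp(o(N^{d-1}))$. This reduces the dynamics to a problem on sets of finite perimeter, which we treat with the $L^1$ theory of phase coexistence~\cite{Bo,CP,W09}. The resulting variational problem is a relaxed form of the one introduced in~\cite{W12}, and our lower bound follows the strategy of that paper. The coarse graining itself requires a mixing estimate for the FK measure in random media. For uniform couplings this estimate is due to Duminil-Copin, Goswami and Raoufi~\cite{DGR}. We start from the same random current identity and, like~\cite{GPPS}, conclude by sprinkling.

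\section{The model and our results}

\subsection{The dilute Ising model and its dynamics}

Fix $d\geq2$, $\beta>0$ and a probability measure $\rho$ on $[0,1]$. The \emph{medium} $J=(J_e)$ is a family of independent variables of law $\rho$, indexed by the nearest-neighbour edges of $\Z^d$. The symbols $\P$ and $\E$ refer to $J$. For finite $\Lambda$, let $\mu^J_\Lambda$ be the Ising measure with weight $\exp(\beta\sum J_{xy}\sigma_x\sigma_y)$ and plus boundary condition, and let $\mu^J$ be its limit as $\Lambda\uparrow\Z^d$. We write $\Lambda_n=[-n,n)^d\cap\Z^d$. Diameters of lattice sets refer to the norm $\|\cdot\|_\infty$, and $*$-connected means connected by steps of $\|\cdot\|_\infty$-length one. The constants $c,C>0$ may change from line to line.

Under the heat-bath Glauber dynamics each spin is resampled at rate one from its conditional law. The semigroup $P_t$ is reversible for $\mu^J$ and preserves increasing functions. Its Dirichlet form is comparable, uniformly in $J$, to
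\[
\cE(f)=\sum_x\mu^J\big[(f(\sigma^x)-f(\sigma))^2\big],
\]
where $\sigma^x$ is $\sigma$ flipped at $x$. The \emph{averaged autocorrelation} is
\[
A(t)=\E\Cov_{\mu^J}(\sigma_0,P_t\sigma_0)=\E\Var_{\mu^J}(P_{t/2}\sigma_0).
\]
By the ergodic theorem it is also the spatial average of the autocorrelation in almost every medium.

We denote by $\Phi^{J,\pi}_\Lambda$ the FK measure on the edges touching $\Lambda$, with $q=2$, $p_e=1-e^{-2\beta J_e}$ and boundary condition $\pi$. The free and wired conditions are $f$ and $w$. For fixed $J$ these measures satisfy the DLR equation and increase with $\pi$, and each edge is closed with conditional probability at least $e^{-2\beta}$. The \emph{Edwards--Sokal measure} gives to $(\sigma,\omega)$ a weight $\prod p_e^{\omega_e}(1-p_e)^{1-\omega_e}$ if $\sigma$ is constant on the clusters of $\omega$, and zero otherwise. Its marginals are the Ising and FK measures. Given $\omega$ the clusters have independent uniform signs, except that clusters which reach a plus boundary, or infinity under $\mu^J$, have sign $+$.

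\subsection{Slab percolation}

Let $S_{N,H}=\{1,\dots,N-1\}^{d-1}\times\{1,\dots,H-1\}$. Assumption (\textbf{SP}) of~\cite{W08} is the following.
\begin{itemize}
\item If $d\geq3$: for some $H$, the probability $\E\Phi^{J,f}_{S_{N,H}}(x\leftrightarrow y)$ is bounded away from zero, uniformly in $N$ and in $x,y\in S_{N,H}\cup\partial S_{N,H}$.
\item If $d=2$: for some $H_N=o(N)$, the $\E\Phi^{J,f}_{S_{N,H_N}}$-probability of a horizontal crossing has a positive limit.
\end{itemize}
We recall from~\cite[Section 2.2]{W08} that (\textbf{SP}) holds for all large $\beta$ when $\P(J_e>0)$ exceeds the bond percolation threshold $p_c$. It is conjectured there to hold in the whole ordered phase. It implies $\P(J_e>0)>p_c$, and it implies percolation:
\begin{equation}\label{eq:theta}
\lim_n\E\Phi^{J,f}_{\Lambda_n}(0\leftrightarrow\partial\Lambda_n)>0 .
\end{equation}
Its main consequence is the next statement, in which a cluster is \emph{crossing} if it touches every face of the cube.

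\begin{theorem}[{\cite[Theorem 2.1]{W08}}]\label{thm:W}
Assume \textup{(\textbf{SP})}. There are $c,\kappa>0$ such that for every cube $\Lambda$ of large side $N$ and every $l\in[\kappa\log N,N]$,
\[
\E\inf_\pi\Phi^{J,\pi}_\Lambda\big(\text{there is a crossing cluster, and no other cluster has diameter}\geq l\big)\geq1-e^{-cl}.
\]
\end{theorem}

\subsection{Surface tension and traps}\label{sec:traps}

Let $B\subset\R^d$ be a closed Euclidean ball of centre $x$, and let $n$ be a unit vector. We denote by $a(B)$ the area of an equatorial disc of $B$, and by $\Lambda(B)$ the set of lattice points at distance at least $2$ from $B^c$. Let $H=\{y:(y-x)\cdot n\leq0\}$. Let $\cD(B,n)$ be the event that no open path of edges touching $\Lambda(B)$ joins $\partial\Lambda(B)\cap H$ to $\partial\Lambda(B)\setminus H$. The free energy of an interface in $B$ is
\[
T^J(B,n)=-\log\Phi^{J,w}_{\Lambda(B)}(\cD(B,n))=\log(Z^+/Z^\pm),
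\]
where $Z^+$ and $Z^\pm$ are the Ising partition functions on $\Lambda(B)$ with plus boundary condition, and with boundary condition $-$ on $H$ and $+$ elsewhere. As the radius of $B$ tends to infinity, set
\[
\tau(n)=\lim\frac{\E T^J(B,n)}{a(B)},\qquad
I(n,s)=\sup_{s'>s}\ \liminf\ \frac{-1}{a(B)}\log\P\big(T^J(B,n)\leq s'a(B)\big).
\]
These are the quenched surface tension and the rate function of its lower deviations~\cite{W09}. Their properties are collected in Lemma~\ref{lem:tension}.

A \emph{droplet} is a set $U\subset\R^d$ of finite volume $|U|$ and finite perimeter $\Per(U)$. It has a reduced boundary $\partial^*U$ and an outer normal $n_U$; we refer to~\cite{Ma} for the standard facts on these notions. Integrals over boundaries are with respect to the $(d-1)$-dimensional Hausdorff measure.

A \emph{trap} is a pair $(U,g)$, where $U$ is a droplet and $g$ is a Borel function on $\partial^*U$ with $0\leq g\leq\tau(n_U)$. It represents a droplet along whose boundary the medium has lowered the surface tension to $g$. Its \emph{cost}, and the free energy of another droplet $V$ in the same medium, are
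\[
\cC(U,g)=\int_{\partial^*U}\big(g+I(n_U,g)\big),\qquad
F_g(V)=\int_{\partial^*V\cap\partial^*U}g+\int_{\partial^*V\setminus\partial^*U}\tau(n_V).
\]
An \emph{$\varepsilon$-chain} is a finite sequence of droplets $(V_k)$ with $|V_k\sd V_{k+1}|\leq\varepsilon$. The \emph{depth} of the trap is
\[
K(U,g)=\sup_{\varepsilon>0}\ \inf\Big\{\max_kF_g(V_k)-F_g(U):\ (V_k)\text{ is an $\varepsilon$-chain from $U$ to }\emptyset\Big\}.
\]

\subsection{Our results}

\begin{theorem}\label{thm:main}
Let $d\geq2$ and assume \textup{(\textbf{SP})}. Then
\[
\lim_{t\to\infty}\frac{\log A(t)}{\log t}=-\alpha,\qquad\text{where}\quad
\alpha=\inf\Big\{\frac{\cC(U,g)}{K(U,g)}:\ K(U,g)>0\Big\}.
\]
The exponent $\alpha$ is positive. It is finite if and only if $\rho$ is not a Dirac mass.
\end{theorem}

Thus arbitrarily weak disorder turns a decay faster than any power into a power law. On the way we prove an equilibrium estimate.

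\begin{theorem}\label{thm:mix}
Assume \textup{(\textbf{SP})}. There is $c>0$ such that for all large $n$ and every edge $e$ at the origin,
\[
\E\big[\Phi^{J,w}_{\Lambda_n}(\omega_e)-\Phi^{J,f}_{\Lambda_n}(\omega_e)\big]\leq e^{-n^c},\qquad
\E\big[\mu^J_{\Lambda_n}(\sigma_0)-\mu^J(\sigma_0)\big]\leq e^{-n^c}.
\]
\end{theorem}

In particular the free and wired infinite volume measures coincide at \emph{every} $\beta$ that satisfies (\textbf{SP}). In~\cite[Theorem 2.3]{W08} this equality is obtained outside a countable set of temperatures.

\subsection{Overview of the paper}

Assumption (\textbf{SP}) is in force from now on. In Section~\ref{sec:two} we build the coarse graining for two samples and prove Theorem~\ref{thm:mix}. In Section~\ref{sec:profiles} we attach a macroscopic profile to each configuration and show that small changes of the profile meet no barrier of surface order. In Section~\ref{sec:weights} we estimate the probability of a profile in a given, possibly atypical, medium. Theorem~\ref{thm:main} is proved in Section~\ref{sec:exponent}.

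\section{A coarse graining for two samples}\label{sec:two}

Let $\bP$ be the product of two Edwards--Sokal measures in the same medium. Each may have free or plus boundary condition, or be the infinite volume plus measure. We write $X=(\sigma,\omega,\sigma',\omega')$. The \emph{disagreement graph} $D(X)$ has vertex set $\{x:\sigma_x\neq\sigma'_x\}$. Its edges are the edges between two such vertices that are open in $\omega$ or in $\omega'$.

Given $L$, the \emph{blocks} are the cubes $\Delta_i=Li+\{0,\dots,L-1\}^d$, and $\Delta_i^k$ is the union of the $\Delta_j$ with $\|j-i\|_\infty\leq k$. We only consider blocks such that $\Delta_i^3$ lies in the domains of both measures.
\begin{itemize}
\item $\Delta_i$ is \emph{regular} for $\omega$ if, in $\Delta_i^2$, there is a crossing cluster which meets $\Delta_i$, and no other cluster has diameter at least $\sqrt L$. We call it the \emph{main cluster} and denote its sign by $\phi_i$ (by $\phi'_i$ for $\omega'$). The main clusters of two adjacent regular blocks are connected.
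\item $\Delta_i$ is \emph{fair} if it is regular for $\omega$ and $\omega'$ and the averages over $\Delta_i$ of $\phi_i\sigma$, $\phi_i'\sigma'$ and $\phi_i\phi_i'\sigma\sigma'$ are all at least $c_0$. The constant $c_0\in(0,1)$ is fixed in Lemma~\ref{lem:fair}.
\item $\Delta_i$ is \emph{good} if it is fair and $D(\phi_i\sigma,\omega,\phi_i'\sigma',\omega')$ has no path of diameter at least $L/2$ in $\Delta_i^1$. Otherwise it is \emph{bad}.
\end{itemize}
A component of $D(X)$ is \emph{long} if its diameter is at least $L$, and \emph{short} otherwise. Note that
\begin{equation}\label{eq:long}
\text{a long component meets no good block with }\phi_i=\phi_i'.
\end{equation}
The main result of this section is the following.

\begin{proposition}\label{prop:cg}
There is $c>0$ such that for all large $L$ and every finite set $\mathcal I$ of blocks,
\[
\E\bP(\text{all blocks of $\mathcal I$ are bad})\leq\exp(-L^c|\mathcal I|).
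\]
\end{proposition}

\subsection{Exchanging the two samples}

\begin{lemma}\label{lem:swap}
Let $E$ be a finite set of edges. Let $V$ be a subset of a fixed finite set of non-boundary vertices, and suppose that $V$ depends on $X$ only through $D(X)$. Let $\mathcal X$ be the event that every edge of $D(X)$ between $V$ and $V^c$ belongs to $E$. For $X\in\mathcal X$ define $\tilde X$ as follows. Exchange $\sigma$ and $\sigma'$ on $V$. Exchange $\omega$ and $\omega'$ on the edges that have both ends in $V$, or one end in $V\cap D(X)$. Finally close $E$ in both configurations. Then
\[
\bP(X\in\mathcal X,\ \tilde X\in\cdot\,)\leq e^{C|E|}\,\bP(\cdot).
\]
\end{lemma}

\begin{proof}
We check that spins and edges are compatible in $\tilde X$. Only the edges $xy$ with $x\in V$ and $y\notin V$ are in question. If $\sigma_x=\sigma'_x$, nothing is exchanged on this edge. If $\sigma_x\neq\sigma'_x$ and $\sigma_y=\sigma'_y$, the edge and both its end spins are exchanged. If both ends are in $D(X)$, the edge is closed in both configurations of $\tilde X$.

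The weight of $X$ is at most $e^{4\beta|E|}$ times that of $\tilde X$. Given $\tilde X$ and the original states of the edges of $E$, one recovers $D(X)$, then $V$, then $X$. So the map is at most $4^{|E|}$ to one. In infinite volume we first condition on the exterior of a large box.
\end{proof}

Take two plus measures on $\Lambda$, $E=\emptyset$, and for $V$ the component of $x$ in $D(X)$. The product $(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)$ equals $4$ if $y\in V$, and otherwise it changes sign in the exchange. Hence
\begin{equation}\label{eq:cov}
\Cov_{\mu^J_\Lambda}(\sigma_x,\sigma_y)=2\,\bP\big(x\leftrightarrow y\text{ in }D(X)\big).
\end{equation}

\subsection{Fair blocks}

\begin{lemma}\label{lem:fair}
For a suitable $c_0$, Proposition~\ref{prop:cg} holds with ``not fair'' in place of ``bad''.
\end{lemma}

\begin{proof}
We first reduce the statement to one block. In a regular block, the clusters that meet $\Delta_i^1$, other than the main one, lie in the interior of $\Delta_i^2$. Their signs relative to $\phi_i$ are therefore independent and uniform. So, given $(\omega,\omega')$, blocks with disjoint $\Delta_i^3$ are fair independently, each with a probability that depends only on the edges touching $\Delta^2_i$. Keep a fixed fraction of $\mathcal I$ for which the sets of edges touching the $\Delta_i^3$ are disjoint. By the DLR equation and the independence of the couplings, it suffices to prove
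\begin{equation}\label{eq:one}
\E\sup_{\pi,\pi'}\big(\text{probability that $\Delta_i$ is not fair, with conditions $\pi,\pi'$ on }\Delta_i^3\big)\leq e^{-L^c}.
\end{equation}
The same reduction applies to good blocks. As the events are local, the bounds pass to infinite volume.

By Theorem~\ref{thm:W}, up to an error $e^{-c\sqrt L}$, a vertex of $\Delta_i$ is in the crossing cluster of $\Delta_i^2$ as soon as it is connected to distance $\sqrt L$. Place $cL^{d/2}$ separated cubes of side $4\lceil\sqrt L\rceil$ in $\Delta_i$. In each, count the vertices within distance $\sqrt L/2$ of the centre that are connected to distance $\sqrt L$ in both $\omega$ and $\omega'$. These counts are increasing, so they dominate their versions under independent free measures in the small cubes. After averaging over $J$, the latter are independent, and their mean is at least $cL^{d/2}$ by~\eqref{eq:theta} and Jensen's inequality. By Hoeffding's inequality there is $c_0>0$ such that, up to an error $\exp(-cL^{d/2})$, the two crossing clusters have at least $2c_0L^d$ common vertices in $\Delta_i$.

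Given such a pair $(\omega,\omega')$, each of the three averages has conditional mean at least $2c_0$. The other clusters have at most $CL^{d/2}$ vertices. The bounded differences inequality, applied to their signs, bounds the probability of a deviation $c_0$ by $\exp(-cL^{d/2})$. This proves~\eqref{eq:one}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mix}}

Let $e=xy$. Here $L$ is large but fixed, and $k=\lfloor n/2L\rfloor$. A \emph{string} is a self-avoiding nearest-neighbour path of $k$ blocks that starts at the block of $x$ or of $y$. Put $k_1=\lfloor 5^{-d}k/4\rfloor$ and $\gamma=1/(d+2)$. Let $\mathcal S$ be the set of $\xi\in\{\pm1\}^{\Lambda_n}$ with the following property: there is a sign $s$ such that $s\xi$ has average at least $c_0/2$ on every union of at least $k_1/2$ blocks taken from one string.

\medskip\noindent\emph{Step 1: the product of the spins.} Let $\sigma$ and $\sigma'$ have plus and free boundary conditions on $\Lambda_n$. We claim that
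\begin{equation}\label{eq:S}
\E\bP(\sigma\sigma'\notin\mathcal S)\leq Ce^{-ck^\gamma}.
\end{equation}
By Lemma~\ref{lem:fair} we may assume that every $*$-connected set of unfair blocks has fewer than $k$ elements. Call a block \emph{$\ell$-exposed} if a $*$-connected set of $\ell$ unfair blocks lies within block distance $\ell$ of it. Two fair blocks with different values of $\phi_i\phi'_i$ are separated by a $*$-connected set of unfair blocks~\cite{DP,Ti}. One of the two lies in the bounding box of that set, and so it is exposed. Hence the blocks that are not exposed are fair and share the same value $s$ of $\phi_i\phi_i'$. It follows that $\sigma\sigma'\in\mathcal S$ unless some string has more than $\theta k$ exposed blocks, where $\theta>0$ depends only on $c_0$ and $d$.

In that case, for some $\ell<k$, more than $\theta k/2\ell^2$ blocks of the string are $\ell$-exposed. Among them we find $j=\lceil c\theta k/\ell^{d+2}\rceil$ blocks at mutual distances larger than $2\ell$. Listed in the order of the string, they have increments of total length at most $k$, so there are at most $(Ck/j)^{dj}$ choices for them. Their sets of unfair blocks are disjoint. For $L$ large the probability of this event is thus at most
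\[
\Big[(C\ell^{d+2}/\theta)^d\,(Ce^{-L^c})^\ell\Big]^j\leq e^{-\ell j}.
\]
Since $(\ell j)^{d+2}\geq c\theta k$, summing over $\ell$ gives~\eqref{eq:S}.

\medskip\noindent\emph{Step 2: random currents.} Let $n_1$ be a current with sources $\{x,y\}$ on $\Lambda_n$ with its boundary identified to one vertex, and let $n_2$ be a sourceless current on the edges inside $\Lambda_n$. Let $Q$ be the product of their weights divided by the two partition functions. Its total mass is $\langle\sigma_x\sigma_y\rangle^+\leq1$. Let $\zeta$ be the set of edges inside $\Lambda_n$ where $n_1+n_2>0$. The switching lemma for nested graphs (see~\cite{ADS}) gives, for $Y\subset\Lambda_n$,
\begin{equation}\label{eq:switch}
Q(\text{each cluster of $\zeta$ contains an even number of points of }Y)=\langle\sigma_x\sigma_y\sigma_Y\rangle^+\langle\sigma_Y\rangle^f .
\end{equation}
Since $\Phi(\omega_e)=p_e(1+\langle\sigma_x\sigma_y\rangle)/2$, the case $Y=\{x,y\}$ shows that
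\[
\Phi^{J,w}_{\Lambda_n}(\omega_e)-\Phi^{J,f}_{\Lambda_n}(\omega_e)\leq Q(x\nleftrightarrow y\text{ in }\zeta).
\]
Give independent uniform signs to the clusters of $\zeta$ and call $\xi$ the resulting configuration. The left side of~\eqref{eq:switch} is $Q(\xi_Y)$. By linearity, $Q(h(\xi))=\bP[\sigma_x\sigma_yh(\sigma\sigma')]$ for every function $h$. Let $\mathcal T$ be the set of $\zeta$ for which $\xi\notin\mathcal S$ has conditional probability at most $c_0/8$. Then~\eqref{eq:S} gives
\begin{equation}\label{eq:T}
\E Q(\zeta\notin\mathcal T)\leq Ce^{-ck^\gamma}.
\end{equation}

\medskip\noindent\emph{Step 3: a dense cluster.} Let $\zeta\in\mathcal T$, and let each of $\mathcal I_x,\mathcal I_y$ be a set of $k_1$ blocks taken from one string. We claim that some cluster of $\zeta$ meets more than half of the blocks of $\mathcal I_x$ and more than half of those of $\mathcal I_y$.

All means in this step are conditional on $\zeta$. Let $s$ be the sign of the average of $\xi$ on $\mathcal I_x$. The absolute value of this average has mean at least $c_0/3$, so $s\xi_v$ has mean at least $c_0/3$ for some vertex $v$. Suppose that the cluster of $v$ misses at least half of the blocks of $\mathcal I_x$, or of $\mathcal I_y$, and let $s'$ be the sign of the average of $\xi$ on those blocks. Then $s'\xi_v$ has mean zero. But $s=s'$ on $\mathcal S$, so $c_0/3\leq2c_0/8$, a contradiction.

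\medskip\noindent\emph{Step 4: sprinkling.} Call $\Delta_i$ \emph{suitable} if no coupling in $\Delta_i^1$ lies in $(0,\varepsilon_L)$, and all paths of positive couplings from $\Delta_i$ to the boundary of $\Delta_i^1$ are joined by positive couplings inside $\Delta_i^1$. Since $\P(J_e>0)>p_c$, this has probability tending to one with $L$ for a small enough $\varepsilon_L>0$, by~\cite{GM,Pi}; compare~\cite[Lemma 4.4]{W08}. Outside an event of $\P$-probability $e^{-k}$, every string therefore has at least $k/2$ suitable blocks. Fix such a medium.

Condition on the parities of $n_1$ and $n_2$. The edges where both are even then belong to $\zeta$ independently, with probabilities $\tanh^2(\beta J_e)$. If the odd edges of $n_1$ do not join $x$ to $y$ inside $\Lambda_n$, they contain a path from $x$ and a path from $y$ to the boundary. Each path visits all the blocks of some string. Choose sets $\mathcal I_x$ and $\mathcal I_y$ of $k_1$ suitable blocks in these two strings, so that the $2k_1$ cubes $\Delta_i^1$ are disjoint.

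In each of these cubes, $\zeta$ contains all the edges with $J_e>0$ with conditional probability at least $c(L)>0$. Let $\delta=k^{\gamma/2-1}$. For $n$ large we can then obtain $\zeta$ from a configuration $\zeta^-$ by \emph{filling} each cube with these edges, independently and with probability $\delta$. The conditional law of $\zeta^-$ is at most $(1-\delta)^{-2k_1}$ times that of $\zeta$.

Suppose $\zeta^-\in\mathcal T$ and consider its cluster given by Step 3. Filling the cube of a block of $\mathcal I_x$ met by this cluster connects the cluster to $x$, and likewise for $y$. By~\eqref{eq:T},
\[
\E Q(x\nleftrightarrow y)\leq e^{-k}+C(1-\delta)^{-2k_1}e^{-ck^\gamma}+2(1-\delta)^{k_1/2}\leq Ce^{-ck^{\gamma/2}}.
\]
This is the first estimate of the theorem.

By monotone coupling it has the following consequence. If $E$ is a set of edges at distance at least $r$ from $\Lambda^c$, and $r$ is large, then
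\begin{equation}\label{eq:TV}
\E\sup_{\pi,\pi'}\big\|\Phi^{J,\pi}_\Lambda|_E-\Phi^{J,\pi'}_\Lambda|_E\big\|_{\rm TV}\leq|E|e^{-r^c}.
\end{equation}
Let $\mathcal O$ be the event that $0$ is connected to distance $n/2$. We have $\mu^J_{\Lambda_n}(\sigma_0)\leq\Phi^{J,w}_{\Lambda_n}(\mathcal O)$. By~\eqref{eq:TV} the right side is close in mean to $\Phi^{J,w}_{\Lambda_{2n}}(\mathcal O)$, which by Theorem~\ref{thm:W} is close in mean to $\mu^J_{\Lambda_{2n}}(\sigma_0)$. Summing the errors over dyadic scales gives the second estimate. \qed

\subsection{Proof of Proposition~\ref{prop:cg}}

We must prove~\eqref{eq:one} for bad blocks. By~\eqref{eq:TV} we may take both conditions on $\Delta_i^3$ to be wired, with plus spins. Theorem~\ref{thm:W} then gives $\phi_i=\phi'_i=+$, up to an error $e^{-c\sqrt L}$. By Lemma~\ref{lem:fair} and~\eqref{eq:cov}, it remains to show that $\E\Cov(\sigma_x,\sigma_y)\leq e^{-L^c}$ for $x,y\in\Delta_i^1$ at distance at least $L/2$.

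Let $\mathcal O_x$ be the event that $x$ is connected to distance $r=L/20$. Then $\langle\sigma_x\sigma_y\rangle\leq\Phi(\mathcal O_x\cap\mathcal O_y)$, and $\E|\langle\sigma_x\rangle-\Phi(\mathcal O_x)|\leq e^{-cr}$ by Theorem~\ref{thm:W}. Finally $\E|\Phi(\mathcal O_x\cap\mathcal O_y)-\Phi(\mathcal O_x)\Phi(\mathcal O_y)|\leq e^{-L^c}$, by~\eqref{eq:TV} in the cube of radius $3r$ around $x$. \qed

\subsection{Solid blocks}

We need one more estimate, for a single sample but of surface order. Fix a large $L_0$. The regular blocks of side $L_0$ dominate a site percolation of density close to one, uniformly in the boundary condition~\cite[Proposition 5.4]{W08}. In such a percolation, a cube contains a cluster of density close to one, except with a probability exponentially small in its surface~\cite[Theorem 1.1]{DP}.

Call a block $\Delta_i$ of side $L\gg L_0$ \emph{solid} if $90\%$ of $\Delta_i^1$ is covered by one connected set of regular $L_0$-blocks, whose enlargements lie in $\Delta_i^1$. Their main clusters belong to one cluster, the \emph{dense cluster} of $\Delta_i$. Adjacent solid blocks have the same dense cluster, and if $\Delta_i$ is also regular, its dense cluster is its main cluster. With the reduction used in Lemma~\ref{lem:fair}, the two results just quoted give
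\begin{equation}\label{eq:solid}
\E\bP(\text{no block of $\mathcal I$ is solid for }\omega)\leq\exp(-cL^{d-1}|\mathcal I|).
\end{equation}

\section{Phase profiles and small moves}\label{sec:profiles}

Let $N$ be the macroscopic scale, and set
\[
S=N^{d-1},\qquad L=\lfloor N^{1/2d}\rfloor,\qquad M=LN^{k_0}.
\]
An event, or a nonnegative random variable, is \emph{negligible} if for every $b$ its averaged probability, or its mean, is at most $e^{-bS}$ for $N$ large. By Theorem~\ref{thm:mix} we can fix the integer $k_0\geq3d$ so that
\[
\delta_J=\mu^J_{\Lambda_M}(\sigma_0)-\mu^J(\sigma_0)
\]
is negligible. By Proposition~\ref{prop:cg}, in any region made of polynomially many blocks,
\begin{equation}\label{eq:few}
\text{the event that more than $S/\log N$ blocks are bad is negligible.}
\end{equation}
Let $b_J$ be the $\bP$-probability of this event in $\Lambda_{4M}$, for two infinite volume samples. We use~\eqref{eq:few} for a single sample as well, by adding an independent second one. Since $L^d\leq\sqrt N$, any $O(S)$ blocks have total volume $o(N^d)$.

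We identify a site $z$ with the cube $z+[0,1)^d$. The \emph{profile} of $\sigma$ is
\[
U_\sigma=N^{-1}\bigcup\Big\{\Delta_i:\ \sum_{x\in\Delta_i}\sigma_x<0\Big\}.
\]
For $W\subset\R^d$ let $\cN(W,r)=\{\sigma:|(U_\sigma\sd W)\cap N^{-1}\Lambda_{2M}|\leq r\}$. A \emph{test function} is a function of the spins in $\Lambda_M$ with values in $[-1,1]$. We write $\mu^J_\cA=\mu^J(\cdot\,|\cA)$.

\begin{proposition}\label{prop:move}
For all $\eta,b>0$ there are $\varepsilon>0$ and $C$ such that the following holds for $N$ large and all $J$ and $W$. If $\cA,\cB\subset\cN(W,\varepsilon)$ have $\mu^J$-probability at least $e^{-bS}$, then for every test function $f$,
\[
\mu^J_\cA\otimes\mu^J_\cB\big[(f(\sigma)-f(\sigma'))^2\big]\leq\frac{e^{\eta S}\,\cE(f)}{\min(\mu^J(\cA),\mu^J(\cB))}+e^{CS}b_J .
\]
\end{proposition}

\subsection{Paths between nearby configurations}

\begin{lemma}\label{lem:path}
Fix $r\in(0,1)$. For $N$ large, all $J$ and $W$, and every test function $f$,
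\[
\bP\big[(f(\sigma)-f(\sigma'))^2;\ \sigma,\sigma'\in\cN(W,r)\big]\leq\exp\big(Cr^{(d-1)/d}S\big)\big(\mu^J(\cN(W,4r))\,\cE(f)+b_J\big),
\]
where $C$ does not depend on $r$.
\end{lemma}

\begin{proof}
At the price of $4b_J$ we assume that at most $S/\log N$ blocks of $\Lambda_{4M}$ are bad. Call a block of $\Lambda_{2M}$ \emph{marked} if it is bad or lies in $N(U_\sigma\sd U_{\sigma'})$. There are at most $3r(N/L)^d$ marked blocks. By~\eqref{eq:long}, they are the only blocks of $\Lambda_{2M}$ met by long components.

Group the blocks into cubic cells of $\ell=\lceil r^{1/d}N/L\rceil$ blocks on a side. One of the $\ell$ diagonal shifts of this grid has at most $Cr(N/L)^d/\ell$ marked blocks adjacent to the faces of the cells. Choose such a shift. List the cells that meet $\Lambda_M$ in a fixed order, and the blocks of each cell in lexicographic order. Let $Y_k$ be the union of the first $k$ blocks. Let $V_k$ consist of the short components of $D(X)$ that meet $Y_k$, together with the vertices of long components that lie in $Y_k$.

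An edge of $D(X)$ that leaves $V_k$ belongs to a long component and leaves $Y_k$. It therefore belongs to the set $E_k$ made of the edges that leave a marked block adjacent to a cell face, and of the edges that leave $Y_k$ inside the current cell. The latter lie on at most $d\ell^{d-1}$ block faces. Hence $|E_k|\leq Cr^{(d-1)/d}S$.

The set $E_k$ is determined by $k$, the shift, and the list of marked blocks adjacent to the cell faces. There are at most $\exp(CSL^{1-d}\log N)=e^{o(S)}$ possibilities for these data, and we apply Lemma~\ref{lem:swap} for each of them. It produces a pair $X^k$, with spins $(\sigma^k,\sigma'^k)$, whose law on the event under consideration is at most $e^{C|E_k|}\bP$.

Suppose that $X^k$ also has at most $S/\log N$ bad blocks in $\Lambda_{4M}$. We claim that $\sigma'^k\in\cN(W,4r)$. The exchange preserves $\sigma\sigma'$ and $\sigma+\sigma'$. Consider an unmarked block that is good for $X^k$. The average of $\sigma\sigma'$ on it is positive, so $\sigma^k$ and $\sigma'^k$ have magnetizations of the same sign. This is the sign of the average of $\sigma+\sigma'$, hence that of $\sigma$. So $U_{\sigma'^k}$ and $U_\sigma$ differ in $N^{-1}\Lambda_{2M}$ by a volume at most $2r+o(1)$, and the claim follows.

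The sequence $(\sigma^k)$ has polynomial length, starts at $\sigma$, and ends at a configuration equal to $\sigma'$ on $\Lambda_M$. Two consecutive terms differ only in one cube $\Delta_i^1$. Let $G_i(\sigma)$ be the largest value of $(f(\hat\sigma)-f(\sigma))^2$ over the $\hat\sigma$ equal to $\sigma$ outside $\Delta_i^1$. Flipping one spin at a time gives $\mu^J(G_i)\leq e^{CL^d}\cE(f)=e^{o(S)}\cE(f)$. For given data, the contribution of $(f(\sigma^{k+1})-f(\sigma^k))^2\leq G_i(\sigma^k)$ is thus at most
\[
e^{C|E_k|}\big(\mu^J(G_i)\,\mu^J(\cN(W,4r))+4b_J\big).
\]
We sum over the data and conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Let $m=\lceil3b/\eta\rceil$ and $\cN_j=\cN(W,4^j\varepsilon)$. Take $\varepsilon$ so small that the prefactor in Lemma~\ref{lem:path} is at most $e^{\eta S/3}$ for $r\leq4^m\varepsilon$. Since $\mu^J(\cN_0)\geq e^{-bS}$, some $j<m$ satisfies $\mu^J(\cN_{j+1})\leq e^{\eta S/3}\mu^J(\cN_j)$. Dividing the inequality of the lemma by $\mu^J(\cA)\mu^J(\cN_j)$, we get
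\[
\mu^J_\cA\otimes\mu^J_{\cN_j}\big[(f(\sigma)-f(\sigma'))^2\big]\leq e^{2\eta S/3}\cE(f)/\mu^J(\cA)+e^{CS}b_J .
\]
The same holds for $\cB$, and the triangle inequality in $L^2$ concludes.
\end{proof}

\subsection{Exponential tightness}

Let $\cP_R$ be the set of droplets of perimeter at most $R$. Their volumes are bounded, and $\cP_R$ is compact in $L^1_{\rm loc}$.

\begin{lemma}\label{lem:tight}
There is $c_1>0$ such that the following holds for every $R$ and all large $N$. There is a deterministic list of $e^{o(S)}$ pairs $(U,M')$, with $M'\in[2M,3M]$, $U\in\cP_R$ and $NU\subset\Lambda_{M'-N^2}$, such that the \emph{classes}
\[
\cA(U,M')=\big\{\sigma:|(U_\sigma\sd U)\cap N^{-1}\Lambda_{M'}|\leq(\log N)^{-1/2}\big\}
\]
cover all configurations except a set of $\E\mu^J$-probability at most $e^{-c_1RS}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:solid}, up to probability $e^{-cRS}$, at most $RS/(2dL^{d-1})$ blocks of $\Lambda_{4M}$ are not solid. Call a block \emph{exceptional} unless it is solid and its dense cluster has sign $+$. A solid block of sign $-$ has a finite dense cluster, so it is surrounded by a $*$-connected set of non-solid blocks. By~\eqref{eq:solid}, outside a negligible event, every such set around a block of $\Lambda_{3M}$ has fewer than $S$ elements.

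The exceptional blocks of $\Lambda_{3M}$ then lie within distance $CSL$ of at most $S$ points. Since $M\geq N^{3d}$, there is a multiple $M'\in[2M,3M]$ of $L$ such that none of them meets $\Lambda_{M'}\setminus\Lambda_{M'-N^2}$. Let $NU$ be the union of the exceptional blocks in $\Lambda_{M'}$. Every face of its boundary belongs to a non-solid block, so $U\in\cP_R$. Inside $\Lambda_{M'}$, the sets $NU$ and $NU_\sigma$ differ only on blocks that are bad or not solid. By~\eqref{eq:few} these have volume $O(N^{d-1/2})$.

It remains to shorten the list. Round $U$ to the union of the grid cubes of side $1/\log N$ of which it fills more than half. By the Poincar\'e inequality the error in volume is at most $CR/\log N$. The rounded set has $O(\log^dN)$ cubes, so there are $\exp(O(\log^{d+1}N))$ possibilities. We keep one $U$ for each rounded set and each $M'$.
\end{proof}

\section{The weight of a phase profile}\label{sec:weights}

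\subsection{Surface tension}

We start from a gluing inequality. Let $B_j$ be disjoint balls, and let $V_0\subset\Z^d$ coincide in each $B_j$ with the half-space that defines $\cD(B_j,n_j)$. Consider an FK measure on a domain that contains the balls. Let $m$ be the number of edges of the domain that leave $V_0$ and touch no $\Lambda(B_j)$. If these edges are closed and all the $\cD(B_j,n_j)$ occur, there is a set $V$, equal to $V_0$ outside the balls, with no open edge of the domain leaving it. As the $\cD(B_j,n_j)$ are decreasing,
\begin{equation}\label{eq:glue}
\text{such a set $V$ exists with probability at least }\exp\Big(-\sum_jT^J(B_j,n_j)-2\beta m\Big).
\end{equation}
The next lemma is essentially in~\cite{W09}, where parallelepipeds are used instead of balls. We abbreviate $T=T^J(B,n)$ and $a=a(B)$. Limits are taken as the radius $h$ of $B$ tends to infinity, with arbitrary centres.

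\begin{lemma}\label{lem:tension}
\begin{enumerate}
\item $T/a\to\tau(n)$ in probability, and $a^{-1}\log\P(T\geq sa)\to-\infty$ for $s>\tau(n)$.
\item $\limsup a^{-1}\log\P(T\leq sa)\leq-I(n,s)\leq\liminf a^{-1}\log\P(T\leq s'a)$ for $s<s'$.
\item $I(n,\cdot)$ is convex and nonincreasing, and $I(n,\tau(n))=0$. There is $C_0$ such that $I(n',s+C_0|n-n'|)\leq I(n,s)$. The function $I$ is lower semicontinuous.
\item $s+I(n,s)\geq c>0$ for all $s\geq0$, and $\tau$ extends to a norm on $\R^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $0\leq T\leq Ca$. Closing the edges at the boundary vertices that change side gives
\begin{equation}\label{eq:lip}
T^J(B,\pm n')\leq T^J(B,n)+C_0|n-n'|a+Ch^{d-2}.
\end{equation}
By~\eqref{eq:glue}, if $B\subset B'$ and the radii differ by $O(1)$, then $T^J(B',n)\leq T^J(B,n)+Ch^{d-2}$. So we may restrict to lattice centres.

Let $\varepsilon>0$ and an unbounded set of radii be given. We can select finitely many of these radii, all larger than $1/\varepsilon$, with the following property. The equatorial disc of every large $B$ is covered, up to a fraction $\varepsilon$, by disjoint balls $B_j\subset B$ with the selected radii and with lattice centres within distance $\sqrt d$ of the disc. Indeed, if the radii are widely separated and used in decreasing order, each covers a fixed fraction of what is left. By~\eqref{eq:glue},
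\begin{equation}\label{eq:sub}
T^J(B,n)\leq\sum_jT^J(B_j,n)+C\varepsilon a,
\end{equation}
and the terms of the sum are independent.

(i) Use radii that realize $\liminf\E T/a$. Then~\eqref{eq:sub} shows that the limit $\tau(n)$ exists. By Hoeffding's inequality the sum exceeds $(\tau(n)+C\varepsilon)a$ with probability at most $e^{-ca}$. Inequality~\eqref{eq:sub} remains true if the layer of small balls is moved to any height in $[0,\varepsilon h]$, and this gives a number of independent attempts that tends to infinity. The bound on upper deviations follows. Together with the convergence of the mean, it implies convergence in probability.

(ii) The first inequality is clear. For the second, take $s''\in(s,s')$, use radii that realize the lower limit for $s''$ in the definition of $I$, and require $T^J(B_j,n)\leq s''a(B_j)$ for all $j$.

(iii) Convexity follows in the same way, by imposing two different bounds on two parts of the disc. The equality $I(n,\tau(n))=0$ follows from (i), and the inequality from~\eqref{eq:lip}. The inequality implies lower semicontinuity, since $I(n,\cdot)$ is nonincreasing and right continuous.

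(iv) Suppose that $\E e^{-T}\geq e^{-c'a}$ for an unbounded set of radii. By~\eqref{eq:glue} and independence, with averaged probability at least $e^{-(c'+C\varepsilon)a}$, no open path in a large ball crosses a layer of bounded thickness around its equator. A central block of side comparable to $h$ is then not solid, so $c'\geq c$ by~\eqref{eq:solid}. Markov's inequality gives $s+I(n,s)\geq c$, and in particular $\tau\geq c$. Finally $\tau$ is the quenched surface tension of~\cite{W09}, because~\eqref{eq:sub} also holds between balls and parallelepipeds, in both directions. The convexity of its homogeneous extension is proved there.
\end{proof}

\subsection{Covers}

In the rest of the paper, $O(\eta)$ denotes a quantity bounded by $C\eta$, where $C$ may depend on the number of droplets involved and on a bound for their perimeters, but not on $\eta$ or $N$.

Let $U$ be a droplet, $x\in\partial^*U$ and $H_x=\{y:(y-x)\cdot n_U(x)\leq0\}$. Let $B$ and $B^+$ be the balls of centre $x$ and radii $h$ and $(1+\eta)h$. We say that $B$ is \emph{$\eta$-adapted} to $U$ if $h\leq\eta$,
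\[
|(U\sd H_x)\cap B^+|<\eta^2h^d,\quad\text{and}\quad|\Per(U;B')-a(B')|\leq\eta\,a(B')\ \text{ for }B'=B,B^+.
\]
Every small enough ball centred at $x$ is adapted. An \emph{$\eta$-cover} of $U$ is a finite family of $\eta$-adapted balls, with disjoint $B^+$, that covers $\partial^*U$ up to measure $O(\eta)$.

Such covers exist, with arbitrarily small radii, by the Vitali--Besicovitch theorem. We use two standard refinements. First, given finitely many integrable functions on the boundary, we may take Lebesgue points as centres. In each ball, every function then differs from its value at the centre by at most $\eta$ on average. Second, the normals of two droplets agree up to sign almost everywhere on their common boundary. So, given finitely many droplets, one family of balls can be chosen such that, for each of these droplets $V$, the balls centred on $\partial^*V$ form an $\eta$-cover of $V$. By~\eqref{eq:lip} the sign of the normal changes $T^J(NB,n)$ by only $o(S)$.

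\subsection{Upper and lower bounds}

Let $U^1,\dots,U^l$ be droplets, each with an $\eta$-cover. Let $z^1_N,\dots,z^l_N\in N^{-1}\Lambda_{3M}$ have mutual distances tending to infinity, and let $W_N=\bigcup_j(U^j+z_N^j)$. Denote by $B_i$ the translated balls of all the covers, by $h_i,n_i,H_i$ their radii, normals and half-spaces, and set $T_i=T^J(NB_i,n_i)$.

\begin{proposition}\label{prop:weight}
For $\eta$ small and $N$ large, outside a negligible set of media,
\begin{align}
\mu^J\big(|(U_\sigma\sd H_i)\cap B_i|\leq2\eta^2h_i^d\text{ for all }i\big)&\leq\exp\Big(-\sum_iT_i+O(\eta)S\Big),\label{eq:up}\\
\mu^J\big(\cN(W_N,O(\eta))\big)&\geq\exp\Big(-\sum_iT_i-O(\eta)S\Big).\label{eq:low}
\end{align}
\end{proposition}

The same random quantity appears in both bounds, and the exceptional set is so small that the bounds apply to the rare media that contain traps.

\begin{proof}
Since $\sum T_i\leq CS$, by Markov's inequality it suffices to prove the bounds up to negligible additive terms. We use the following remark twice. If a connected family of blocks contains at most $S/\log N$ irregular ones, its regular blocks form $o(S)$ components. Hence
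\begin{equation}\label{eq:colour}
\text{given $\omega$, any admissible signs of the main clusters have probability at least }e^{-o(S)}.
\end{equation}

\medskip\noindent\emph{Step 1: from a profile to a disconnection.} This is the minimal section argument~\cite{Bo}. Consider one ball $B=NB_i$, of radius $h=Nh_i$, and measure heights from its centre in the direction $n_i$. Let $\cD'_i$ be the event that no open path of edges touching $\Lambda(B)$ goes from below height $-3\eta h$ to above height $3\eta h$.

Assume the event in~\eqref{eq:up}, and that $\Lambda_{4M}$ has at most $S/\log N$ bad blocks. Call a block \emph{wrong} if it is bad, or not contained in $B$, or if its magnetization does not have the sign of its height. By averaging, there is an integer $s\in[\eta h,2\eta h]$ such that the two sections of $B$ at heights $\pm s$ are within distance one of at most $C\eta(h/L)^{d-1}$ wrong blocks. Close the edges that cross these sections and touch a wrong block. There are at most $C\eta h^{d-1}$ such edges, and $e^{o(S)}$ possibilities for the set they form.

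The new configuration is in $\cD_i'$. Otherwise a long open path would meet a good block of sign $+$ and a good block of sign $-$, and it would belong to the main clusters of both. We do this in all the balls. Since the $\cD_i'$ are decreasing, the left side of~\eqref{eq:up} is at most
\[
e^{O(\eta)S}\prod_i\Phi^{J,f}_{\Lambda(NB_i)}(\cD'_i)
\]
up to a negligible term.

\medskip\noindent\emph{Step 2: from free to wired.} To finish the proof of~\eqref{eq:up} we show that, up to a negligible term,
\begin{equation}\label{eq:fw}
\Phi^{J,f}_{\Lambda(B)}(\cD'_i)\leq e^{C\eta h^{d-1}}\,\Phi^{J,w}_{\Lambda(B)}(\cD(B,n_i)).
\end{equation}
Let $(\sigma,\omega)$ be free and $(\sigma',\omega')$ be plus on $\Lambda(B)$. Let $\mathcal X$ be the event that $\omega\in\cD_i'$, that at most $S/\log N$ blocks are bad, and that all main clusters of both samples have sign $+$. By~\eqref{eq:few} and~\eqref{eq:colour}, the left side of~\eqref{eq:fw} is at most $e^{o(S)}\bP(\mathcal X)$ up to a negligible term.

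On $\mathcal X$ there is an integer $s\in[4\eta h,5\eta h]$ such that the sections at heights $\pm s$ are within distance one of $O(SL/N)$ bad blocks. Let $E$ consist of two kinds of edges:
\begin{itemize}
\item those that cross the two sections and touch a bad block, or a block too close to the boundary to be considered;
\item those between $\Lambda(B)$ and $\partial\Lambda(B)$ with heights in $[-6\eta h,6\eta h]$.
\end{itemize}
Then $|E|\leq C\eta h^{d-1}$, and there are $e^{o(S)}$ possibilities for $(s,E)$. Let $Y$ be the part of $\Lambda(B)$ between heights $-s$ and $s$. Let $V$ be the set of vertices of $\Lambda(B)$ that lie in $Y$ or in a short component of $D(X)$ meeting $Y$. By~\eqref{eq:long}, every edge of $D(X)$ that leaves $V$ is in $E$, so Lemma~\ref{lem:swap} applies.

After the exchange, the wired configuration is contained in $\omega$ on the edges inside $Y$, and it is closed on $E$. It therefore belongs to $\cD(B,n_i)$. This proves~\eqref{eq:fw}.

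\medskip\noindent\emph{Step 3: the lower bound.} Consider one droplet $U^j$ with its cover. For each ball, Fubini's theorem gives a sphere strictly between $\partial B_i$ and $\partial B_i^+$ on which $U^j$ and $H_i$ differ on an area at most $2\eta h_i^{d-1}$. Replace $U^j$ by $H_i$ inside this sphere, and then intersect with a suitable large ball. We obtain a bounded droplet $U'$ that equals $H_i$ in a neighbourhood of each $B_i$. It satisfies $|U'\sd U^j|=O(\eta)$, and its perimeter outside the interiors of the $B_i$ is $O(\eta)$.

Discretize $U'$ as $\{z\in\Z^d:(z+u)/N\in U'+z_N^j\}$, with $u$ uniform in $[0,1]^d$. On average this set has $O(\eta)S$ boundary edges outside the balls, and after rescaling it converges to $U'$ in $L^1$. Fix a $u$ for which both properties hold. Inside each $NB_i$ replace the set by $NH_i$, which adds $o(S)$ edges outside the $\Lambda(NB_i)$. Taking the union over $j$ gives a finite set $V_0$, to which~\eqref{eq:glue} applies with $m=O(\eta)S$.

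With probability at least $\exp(-\sum T_i-O(\eta)S)$ there is thus a finite union of clusters $V$ that equals $V_0$ outside the balls. Using~\eqref{eq:few} and~\eqref{eq:colour} in $\Lambda_{4M}$, give the sign $-$ to the main clusters in $V$ and the sign $+$ to the others. Then, in $\Lambda_{2M}$, the sets $NU_\sigma$ and $V_0$ differ only on blocks that are bad, meet a ball, or contain a boundary edge of $V_0$. These blocks have total volume $O(\eta)N^d$, and~\eqref{eq:low} follows.
\end{proof}

\section{The exponent}\label{sec:exponent}

\subsection{Upper bound on the autocorrelation}

Fix $0<\alpha'<\alpha$ and $\eta\in(0,1)$. Choose $R$ with $c_1R\geq\alpha'$, and take $\varepsilon$ from Proposition~\ref{prop:move} with $b=\alpha'+2$. Say that a class $\cA$ of Lemma~\ref{lem:tight} is \emph{free} in the medium $J$ if there are sets $W_1,\dots,W_m=\emptyset$, with $m\leq N$, such that
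\[
\cA\subset\cN(W_1,\varepsilon),\qquad|W_k\sd W_{k+1}|\leq\varepsilon/2,\qquad
\mu^J(\cN(W_k,\varepsilon/2))\geq e^{-(1+\eta)S}\mu^J(\cA).
\]

\begin{lemma}\label{lem:free}
Uniformly over the classes, $\E\big[\mu^J(\cA);\ \cA\text{ is not free}\big]\leq e^{-(\alpha'-o(1))S}$.
\end{lemma}

\begin{proof}
It suffices to show that every sequence of classes $\cA_N=\cA(U_N,M'_N)$ has a subsequence that satisfies the bound.

\medskip\noindent\emph{Step 1: the limiting droplets.} By the relative isoperimetric inequality, the sum of $|U_N\cap Q|^{(d-1)/d}$ over the unit grid cubes $Q$ is bounded. So the volume of $U_N$ outside its $k$ heaviest cubes is at most $Ck^{-1/d}$. Fix $k$ that makes this smaller than $\varepsilon/2$. Along a subsequence, group these cubes according to whether their distances stay bounded, and use the compactness of $\cP_R$. We obtain droplets $U^1,\dots,U^l$, and points $z_N^j$ at bounded distance from $U_N$ and with diverging mutual distances, such that
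\[
U_N-z^j_N\to U^j\text{ in }L^1_{\rm loc},\qquad\limsup_N\Big|U_N\sd\bigcup_j(U^j+z^j_N)\Big|\leq\varepsilon/2 .
\]

\medskip\noindent\emph{Step 2: finitely many chains suffice.} Let $\mathcal G^j$ be the set of $g$ such that $(U^j,g)$ is a trap of cost at most $\alpha'$. By Lemma~\ref{lem:tension}(iii) and Fatou's lemma, $\mathcal G^j$ is convex, bounded and closed in $L^2(\partial^*U^j)$. Hence it is weakly compact. Since $\alpha'<\alpha$, every $g\in\mathcal G^j$ has $K(U^j,g)<1$. So there is an $\varepsilon/2$-chain $(V_k)$ from $U^j$ to $\emptyset$ with
\begin{equation}\label{eq:chain}
\max_kF_g(V_k)<F_g(U^j)+1 .
\end{equation}
For a given chain, \eqref{eq:chain} is a weakly open condition on $g$. We can therefore fix finitely many chains such that every $g\in\mathcal G^j$ satisfies~\eqref{eq:chain} for one of them.

\medskip\noindent\emph{Step 3: the trap defined by the medium.} Let $\eta'>0$ be small. For each $j$, take one family of balls $B_i$ that provides $\eta'$-covers of $U^j$ and of all the droplets in its chains. We use Lebesgue points $x_i$ of the normals and of the indicator functions of the reduced boundaries. Let $a_i=a(B_i)$, and let $T_i$ be the free energy of the ball $N(B_i+z_N^j)$. Let $s_i$ be $T_i/(a_iS)$ rounded up to a multiple of $\eta'$. By Lemma~\ref{lem:tension}(i), outside a negligible event, $s_i\leq\tau(n_i)+2\eta'$ for all $i$.

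Write $n=n_{U^j}$ and define $g^j$ on $\partial^*U^j$ by
\[
g^j(y)=\min\{\tau(n(y)),\ s_i+C_0|n(y)-n_i|\}\qquad\text{if $y\in B_i$ and }x_i\in\partial^*U^j,
\]
and by $g^j=\tau(n)$ elsewhere. In these balls $|g^j-s_i|\leq2\eta'+C|n-n_i|$. Hence, for every droplet $V$ in the chains of $U^j$,
\begin{equation}\label{eq:riem}
\frac1S\sum_{x_i\in\partial^*V}T_i\leq F_{g^j}(V)+O(\eta'),\qquad
\frac1S\sum_{x_i\in\partial^*U^j}T_i=F_{g^j}(U^j)+O(\eta').
\end{equation}
By Lemma~\ref{lem:tension}(iii) we also have
\begin{equation}\label{eq:cost}
\cC(U^j,g^j)\leq(1+\eta')\sum_{x_i\in\partial^*U^j}a_i\big(s_i+I(n_i,s_i)\big)+O(\eta').
\end{equation}
For $N$ large the translated balls lie in $N^{-1}\Lambda_{M'_N}$, and $\cA_N$ is contained in the event of~\eqref{eq:up} for the covers of $U^1,\dots,U^l$. So, outside a negligible event,
\begin{equation}\label{eq:muA}
\mu^J(\cA_N)\leq\exp\Big(-S\sum_jF_{g^j}(U^j)+O(\eta')S\Big).
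\end{equation}

\medskip\noindent\emph{Step 4: conclusion.} Suppose first that $g^j\in\mathcal G^j$ for every $j$. Start from $W_1=\bigcup_j(U^j+z_N^j)$ and remove the droplets one after the other, each along a chain that satisfies~\eqref{eq:chain} for $g^j$. By~\eqref{eq:low} and~\eqref{eq:riem}, outside a negligible event, every set $W_k$ so obtained has
\[
\mu^J(\cN(W_k,\varepsilon/2))\geq\exp\Big(-S\sum_jF_{g^j}(U^j)-S-O(\eta')S\Big).
\]
In view of~\eqref{eq:muA}, the class $\cA_N$ is then free, provided that $\eta'$ is small enough.

Suppose now that $g^j\notin\mathcal G^j$ for some $j$. The vector $(s_i)$ indexed by the $x_i\in\partial^*U^j$ takes boundedly many values. By independence and Lemma~\ref{lem:tension}(ii), a given value has probability at most $\exp(-S\sum a_iI(n_i,s_i)+o(S))$, or is negligible if the sum is infinite. By~\eqref{eq:riem} and~\eqref{eq:muA} it implies $\mu^J(\cA_N)\leq\exp(-S\sum a_is_i+O(\eta')S)$. By~\eqref{eq:cost} the product of these two bounds is at most $e^{-(\alpha'-O(\eta'))S}$. We let $N\to\infty$ and then $\eta'\to0$.
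\end{proof}

Let $f$ be a test function and $\bar f$ its conditional mean on $\cN(\emptyset,\varepsilon/2)$. Let $\cA$ be a free class with $\mu^J(\cA)\geq e^{-\alpha'S}$. Apply Proposition~\ref{prop:move} to consecutive terms of the sequence $\cA,\cN(W_1,\varepsilon/2),\dots,\cN(W_m,\varepsilon/2)$. This gives
\[
\mu^J\big[(f-\bar f)^2;\cA\big]\leq N^2e^{(1+2\eta)S}\cE(f)+e^{CS}b_J .
\]
On the other classes, and outside all classes, we bound $(f-\bar f)^2$ by $4$. Lemmas~\ref{lem:tight} and~\ref{lem:free} then yield a weak Poincar\'e inequality: for $N$ large and all test functions,
\begin{equation}\label{eq:wp}
\Var_{\mu^J}(f)\leq e^{(1+3\eta)S}\cE(f)+r_J,\qquad\E r_J\leq e^{-(\alpha'-o(1))S},
\end{equation}
where $r_J$ does not depend on $f$.

Let $f_t=P_t\sigma_0$, and let $\hat f_t$ be its analogue for the dynamics in $\Lambda_M$ with plus boundary condition. Then $\hat f_t$ is an increasing test function. By monotonicity, $\hat f_t\geq f_t$ and $\mu^J(\hat f_t)\leq\mu^J_{\Lambda_M}(\hat f_t)=\mu^J_{\Lambda_M}(\sigma_0)$. Hence
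\[
\mu^J\big[(\hat f_t-f_t)^2\big]\leq2\delta_J,\qquad\cE(\hat f_t)\leq2\cE(f_t)+CM^d\delta_J .
\]
So~\eqref{eq:wp} also holds for $f_t$, up to a constant factor and a negligible term that do not depend on $t$. The function $v(t)=\Var_{\mu^J}(f_t)$ satisfies $v'\leq-c\,\cE(f_t)$, and Gr\"onwall's lemma gives
\[
A(2t)=\E v(t)\leq\exp\big(-cte^{-(1+3\eta)S}\big)+e^{-(\alpha'-o(1))S}.
\]
Take the largest $N$ with $e^{(1+4\eta)S}\leq t$. We find $\limsup\log A(t)/\log t\leq-\alpha'/(1+4\eta)$, and we let $\eta\to0$ and $\alpha'\uparrow\alpha$.

\subsection{Lower bound on the autocorrelation}

Let $(U,g)$ be a trap of finite cost $\cC$, let $0<\kappa<K(U,g)$, and write $F=F_g$. Fix $\varepsilon>0$ such that every $\varepsilon$-chain from $U$ to $\emptyset$ contains a droplet with $F>F(U)+\kappa$. Fix $R\geq\Per(U)$ with $c_1R/2>\cC+\kappa+1$, and let $\eta$ be small.

\medskip\noindent\emph{Step 1: a bottleneck.} Choose a compact set $\Gamma\subset\partial^*U$ with $\Per(U;\Gamma^c)\leq\eta$, and an open cube $Q\supset\Gamma$ with $|U\setminus Q|\leq\eta$. Since $\tau$ is a norm, intersecting $V$ with $Q$ does not increase $\int_{\partial^*V}\tau(n_V)$. It does not change $\partial^*V\cap\Gamma$ either. Hence
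\[
F(V\cap Q)\leq F(V)+O(\eta)\qquad\text{for every droplet }V.
\]
Let $\cR$ be the set of droplets contained in $Q$ that can be reached from $U$ by an $\varepsilon$-chain along which $F\leq F(U)+\kappa$. It contains $U\cap Q$, and its elements have volume larger than $\varepsilon$. With distances taken in $L^1$, define
\[
\cA=\{\sigma:\dist(U_\sigma\cap Q,\cR)\leq\varepsilon/2\},\qquad
\mathcal V=\{V\in\cP_R:\ \varepsilon/4\leq\dist(V\cap Q,\cR)\leq3\varepsilon/4\}.
\]
Let $\partial\cA$ be the set of configurations at which one spin flip can change $1_\cA$. If $V\in\mathcal V$, then $V\cap Q$ is within $\varepsilon$ of $\cR$ but not in $\cR$. Therefore
\begin{equation}\label{eq:high}
F(V)\geq F(U)+\kappa-O(\eta)\qquad\text{for all }V\in\mathcal V.
\end{equation}

Give each $V\in\mathcal V$ an $\eta$-cover centred at Lebesgue points of $n_V$ and $1_\Gamma$. We require that the balls centred on $\Gamma$, which we call \emph{shared}, be adapted to $U$ as well. We require that the other balls, which we call \emph{new}, have $B_i^+\cap\Gamma=\emptyset$. The inequalities $|(\,\cdot\sd H_i)\cap B_i|<\eta^2h_i^d$ define a neighbourhood of $V$ in $L^1_{\rm loc}$. Since $\mathcal V$ is compact, it is covered by the neighbourhoods of finitely many droplets $V_1,\dots,V_m$.

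Let $\mathcal O_k$ be the event of~\eqref{eq:up} for the cover of $V_k$. For $N$ large, if a configuration of $\partial\cA$ lies in a class $\cA(V,M')$, then $V\in\mathcal V$, and the configuration lies in some $\mathcal O_k$. By Lemma~\ref{lem:tight} and Markov's inequality, outside a set of media of probability $e^{-c_1RS/2}$,
\begin{equation}\label{eq:bd}
\mu^J(\partial\cA)\leq\sum_k\mu^J(\mathcal O_k)+e^{-c_1RS/2}.
\end{equation}

\medskip\noindent\emph{Step 2: the medium.} Take an $\eta$-cover $(b_j)$ of $U$ whose centres $y_j\in\Gamma$ are Lebesgue points of $1_\Gamma$, $g$ and $I(n_U,g)$. We take its radii so small that two conditions hold for every $k$.
\begin{itemize}
\item No $b_j$ meets a new ball of $V_k$.
\item The shared balls of $V_k$, together with the $b_j$ such that $b_j^+$ meets no shared $B_i^+$, form an $\eta$-cover of $U$. We call it the $k$th \emph{mixed cover}.
\end{itemize}
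The second condition can be met because $\Per(U;B_i^+\setminus B_i)\leq C\eta\,a(B_i)$ for shared balls.

Let $\mathcal M$ be the set of media such that
\begin{align*}
T^J(Nb_j,n_U(y_j))&\leq(g(y_j)+\eta)\,a(b_j)S&&\text{for all }j,\\
T^J(NB_i,n_i)&\geq(\tau(n_i)-\eta)\,a(B_i)S&&\text{for all new balls.}
\end{align*}
The conditions of the first line are independent of each other and of the second line. By Lemma~\ref{lem:tension}(i) and (ii),
\[
\P(\mathcal M)\geq\exp\Big(-S\int_{\partial^*U}I(n_U,g)-O(\eta)S\Big).
\]
By the choice of $R$, this bound still holds after we remove from $\mathcal M$ the media for which~\eqref{eq:bd} fails, or for which Proposition~\ref{prop:weight} fails for one of our finitely many covers.

Let $J\in\mathcal M$. Applying~\eqref{eq:low} to the cover $(b_j)$ of $U$, and to the empty droplet, we get
\begin{equation}\label{eq:mass}
\mu^J(\cA)\geq e^{-(F(U)+O(\eta))S},\qquad\mu^J(\cA^c)\geq e^{-O(\eta)S}.
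\end{equation}
Next apply~\eqref{eq:up} to the cover of $V_k$, and~\eqref{eq:low} to the $k$th mixed cover of $U$. The shared balls cancel. They cover $\Gamma\cap\partial^*V_k$ up to measure $O(\eta)$, so
\[
\frac1S\log\frac{\mu^J(\cA)}{\mu^J(\mathcal O_k)}\geq\int_{\partial^*V_k\setminus\Gamma}\tau(n_{V_k})-\int_{\Gamma\setminus\partial^*V_k}g-O(\eta)\geq F(V_k)-F(U)-O(\eta).
\]
With~\eqref{eq:high}, \eqref{eq:bd} and~\eqref{eq:mass} this gives
\begin{equation}\label{eq:neck}
\mu^J(\partial\cA)\leq e^{-(\kappa-O(\eta))S}\mu^J(\cA).
\end{equation}

\medskip\noindent\emph{Step 3: back to one spin.} Let $\Sigma$ be the sum of the spins in the blocks that meet $NQ$. The functions $\Sigma\pm1_\cA$ are increasing. By the FKG inequality, $\Cov(\Sigma+1_\cA,P_t(\Sigma-1_\cA))\geq0$. Using reversibility and the spectral theorem,
\[
\Cov(\Sigma,P_t\Sigma)\geq\Cov(1_\cA,P_t1_\cA)\geq\mu^J(\cA)\mu^J(\cA^c)-CtN^d\mu^J(\partial\cA).
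\]
The left side is nonnegative for every $J$. By the Cauchy--Schwarz inequality and translation invariance, its mean is at most $CN^{2d}A(t)$. We restrict the mean to $\mathcal M$ and use~\eqref{eq:mass} and~\eqref{eq:neck}. There is $C'$, independent of $\eta$, such that for $N$ large
\[
A(t)\geq e^{-(\cC+C'\eta)S}\qquad\text{whenever }t\leq e^{(\kappa-C'\eta)S}.
\]
Take the smallest admissible $N$, and then let $t\to\infty$, $\eta\to0$ and $\kappa\uparrow K(U,g)$. We obtain $\liminf\log A(t)/\log t\geq-\cC(U,g)/K(U,g)$. This proves the first assertion of Theorem~\ref{thm:main}.

\subsection{Positivity and finiteness}

Write $\Per_\tau(V)=\int_{\partial^*V}\tau(n_V)$. Shrinking $U$ by homotheties gives $\varepsilon$-chains for every $\varepsilon$, and so
\[
K(U,g)\leq\Per_\tau(U)-F_g(U)\leq C\Per(U).
\]
By Lemma~\ref{lem:tension}(iv), $\cC(U,g)\geq c\Per(U)$. Hence $\alpha>0$. If $\rho$ is a Dirac mass, then $I(n,s)=\infty$ for $s<\tau(n)$. A trap of finite cost then has $g=\tau(n_U)$ and depth zero, so $\alpha=\infty$.

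Assume from now on that $\rho$ is not a Dirac mass.

\begin{lemma}\label{lem:strict}
There is $\theta\in(0,1)$ such that $I(n,(1-\theta)\tau(n))$ is bounded in $n$.
\end{lemma}

\begin{proof}
Let $J_0$ be the minimum of the support of $\rho$. Let $\tau_0$ and $m_0$ be the surface tension and the spontaneous magnetization for constant couplings $J_0$. In a fixed ball, $T^J\leq T^{J_0}+1$ has positive probability, by continuity. By~\eqref{eq:sub}, $I(n,s)<\infty$ for $s>\tau_0(n)$. In view of Lemma~\ref{lem:tension}(iii) and the compactness of the sphere, it suffices to prove that $\tau_0(n)<\tau(n)$ for all $n$.

If $m_0=0$, then $\tau_0$ vanishes in the coordinate directions~\cite{BLP}, hence in all directions by convexity, and we are done. If $m_0>0$, we use the argument of Lebowitz and Pfister~\cite{LP}. For $e=xy$ we have $\partial T/\partial J_e=\beta w_e$, where $w_e=\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^\pm$. Let $u_x=\langle\sigma_x\rangle^\pm/\langle\sigma_x\rangle^+$. For all couplings $J\geq J_0$, the inequality of Lebowitz~\cite{Le} gives
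\[
w_e\geq\big|\langle\sigma_x\rangle^+\langle\sigma_y\rangle^\pm-\langle\sigma_x\rangle^\pm\langle\sigma_y\rangle^+\big|\geq m_0^2\,|u_x-u_y| .
\]
There are $c\,a(B)$ disjoint lattice lines from the minus to the plus part of the boundary, and along each of them $u$ goes from $-1$ to $1$. So $\sum_ew_e\geq c\,a(B)$.

As a function of $v=\tanh\beta J_e$ alone, $T$ has the form $C+\log\frac{1+vr}{1+vr'}$ with $r,r'\in[-1,1]$. Hence $w_e$ changes by at most a bounded factor when $J_e$ varies in $[0,1]$. Let $J^s=J_0+s(J-J_0)$. By independence,
\[
\frac{d}{ds}\E T^{J^s}=\beta\sum_e\E\big[(J_e-J_0)\,w_e(J^s)\big]\geq c\,\E[J_e-J_0]\sum_e\E w_e(J^s)\geq c\,a(B).
\]
Integrating over $s\in[0,1]$ gives $\tau(n)\geq\tau_0(n)+c$.
\end{proof}

Let $U$ be the Wulff crystal of $\tau$, and let $g=(1-\theta)\tau(n_U)$. By Lemma~\ref{lem:strict} this trap has finite cost. For a droplet $V$, let $p_1$ and $p_2$ be the integrals of $\tau$ over $\partial^*V\setminus\partial^*U$ and over $\partial^*U\setminus\partial^*V$, and let $v=|U\sd V|$. The isoperimetric inequality and the Wulff inequality give
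\[
p_1+p_2=\Per_\tau(U\sd V)\geq cv^{(d-1)/d},\qquad p_1-p_2=\Per_\tau(V)-\Per_\tau(U)\geq-Cv .
\]
Therefore
\[
F_g(V)-F_g(U)=p_1-(1-\theta)p_2=\tfrac\theta2(p_1+p_2)+(1-\tfrac\theta2)(p_1-p_2)\geq c\theta v^{(d-1)/d}-Cv .
\]
For a small $v_0>0$, the right side has a positive minimum on $[v_0,2v_0]$. Every $v_0$-chain from $U$ to $\emptyset$ contains a droplet with $v$ in this interval. Thus $K(U,g)>0$ and $\alpha<\infty$. This completes the proof of Theorem~\ref{thm:main}.

\section{Conclusion}

In the regime of slab percolation, the droplet picture of Huse and Fisher is exact on the logarithmic scale. The exponent of the averaged autocorrelation depends on the microscopic model only through two equilibrium quantities, the quenched surface tension and the rate function of its lower deviations.

We have not solved the variational problem. It would be interesting to know whether an optimal trap exists and what its shape is. The corrections to the power law, and the behaviour of $\alpha$ near the critical temperature, also remain open.

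\end{document}
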